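\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\A{{\mathcal A}}
\def\ddd{{\mathcal D}}
\newcommand{\Han}{\mathrm{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\BMO}{BMO}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{statement}{Statement}
\newtheorem*{thmmain}{Theorem \ref{thm:main}}
\newtheorem*{thmbidisc}{Theorem \ref{thm:bidisc}}
\newtheorem*{thmtoep}{Theorem \ref{thm:toep}}

\begin{document}

\title[Nehari's theorem for convex polytopes]{Nehari's theorem for convex polytopes holds only in one variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
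Carlsson and Perfekt stated that every bounded integral Hankel operator on a simple convex polytope in $\R^d$ has a bounded symbol. We show that this is true only for $d=1$, where we give a short proof. For $d\geq 2$ no proof can exist, because there is a counterexample on every convex polytope. Our elementary construction also disproves Nehari's theorem for the polydisc, from which the statement for polytopes was deduced: there are analytic polynomials in two variables, with $L^2$-norm $1$ and arbitrarily small $L^1$-norm, whose Hankel forms have norm at most $13$. It follows that finite multi-level block Toeplitz matrices cannot be extended to infinite ones with uniform control of the norm.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Xi\subset\R^d$ be a non-empty open convex set, and put $\Omega=2\Xi$. Each distribution $f\in\ddd'(\Omega)$ generates a general domain Hankel operator,
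$$\Gamma_f(g)(x)=\Gamma_{f,\Xi}(g)(x)=\int_\Xi f(x+y)g(y)\,dy,\quad x\in\Xi,\ g\in C_c^\infty(\Xi).$$
We call $b\in L^\infty(\R^d)$ a \textit{bounded symbol} of $\Gamma_f$ if $\hat b|_\Omega=f$, the Fourier transform being normalized by $\hat g(\xi)=\int g(x)e^{-2\pi i x\cdot\xi}\,dx$. An operator with a bounded symbol is bounded on $L^2(\Xi)$. The converse was proved by Nehari \cite{Nehari} for the half-line $\R_+=(0,\infty)$, and by Rochberg \cite{Rochberg} for intervals. The main theorem of \cite{CP} asserts it in all dimensions.

\begin{statement}[Carlsson--Perfekt \cite{CP}]
If $\Xi\subset\R^d$ is a simple convex polytope, then every bounded operator $\Gamma_f$ on $L^2(\Xi)$ has a bounded symbol $b$, with $c\|b\|_\infty\leq\|\Gamma_f\|\leq\|b\|_\infty$ for a constant $c=c(\Xi)>0$.
\end{statement}

The argument of \cite{CP} is a reduction to the case $\Xi=\R_+^d$, which is quoted from Ferguson--Lacey \cite{FL} and Lacey--Terwilleger \cite{LT}. The proof of the quoted result was later found to contain a gap \cite{HTV}, and it has since been regarded as an open problem \cite{BP,LW}.

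One would like to have a simpler proof of the Statement, independent of \cite{FL,LT}. We give one only for $d=1$. In every other dimension \textit{the Statement is false}, and so is the result that it was reduced to.

\begin{thmmain}
Let $\Xi\subset\R^d$ be an open convex polytope, simple or not.
\begin{enumerate}
\item[(a)] If $d=1$, every bounded $\Gamma_f$ has a bounded symbol with $\frac13\|b\|_\infty\leq\|\Gamma_f\|\leq\|b\|_\infty$.
\item[(b)] If $d\geq2$, there is $f\in\ddd'(2\Xi)$ such that $\Gamma_f$ is bounded but has no bounded symbol. This is also the case for $\Xi=\R_+^d$.
\end{enumerate}
\end{thmmain}

Part (a) is Rochberg's theorem, and we claim no novelty for it. Part (b) comes from the following result on the bidisc, in which $\|p\|_\Han$ is the norm of the Hankel form $(g,h)\mapsto\int_{\T^2}gh\bar p$ on $H^2(\T^2)$.

\begin{thmbidisc}
For every $\varepsilon>0$ there is an analytic polynomial $p$ in two variables such that
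$$\|p\|_{L^2(\T^2)}=1,\qquad \|p\|_{L^1(\T^2)}<\varepsilon,\qquad \|p\|_\Han\leq13.$$
\end{thmbidisc}

Its proof consists of one induction and one change of variables. No product $\BMO$ theory is involved, and we use nothing beyond textbook analysis. The same polynomials refute the application to matrix completion given in \cite{CP}.

\begin{thmtoep}
Let $d\geq2$ and $C>0$. There is a finite $d$-multilevel block Toeplitz matrix $T$ such that every infinite $d$-multilevel block Toeplitz matrix extending $T$ has norm greater than $C\|T\|$.
\end{thmtoep}

Section~\ref{sec:background} fixes notation and describes the earlier work that we draw on. The counterexample is built in Section~\ref{sec:tori}, on a torus of high dimension, and is moved to the bidisc in Section~\ref{sec:transfer}. Polytopes are treated in Section~\ref{sec:hankel}, and Toeplitz matrices in Section~\ref{sec:toep}.

\section{Further background and related results}\label{sec:background}

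\subsection{Distribution symbols}
Write $(f,\varphi)$ for the action of a distribution on a test function. Since $\int\Gamma_f(g)h=(f,g*h)$, we have
$$\|\Gamma_f\|=\sup\{|(f,g*h)|\,:\,g,h\in C_c^\infty(\Xi),\ \|g\|_2=\|h\|_2=1\}.$$
A function $b$ is a symbol when $(f,\varphi)=\int b\hat\varphi$ for all $\varphi\in C_c^\infty(\Omega)$. Taking $\varphi=g*h$ shows that $\|\Gamma_f\|\leq\|b\|_\infty$, in every dimension. By the Hahn--Banach theorem, $\Gamma_f$ has a symbol with $\|b\|_\infty\leq C$ if and only if
\begin{equation}\label{eq:dual}
|(f,\varphi)|\leq C\|\hat\varphi\|_1,\quad \varphi\in C_c^\infty(\Omega).
\end{equation}
An invertible affine change of variables in $\Xi$, with the corresponding change of $f$, preserves both $\|\Gamma_f\|$ and the best constant in \eqref{eq:dual}.

\subsection{Hankel forms on the bidisc}
Let $\N=\{0,1,2,\ldots\}$, and give all tori their normalized Haar measure. For an analytic polynomial $p(z,w)=\sum_{m\in\N^2}a_mz^{m_1}w^{m_2}$, let
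$$\|p\|_\Han=\sup\Big|\int_{\T^2}gh\bar p\,\Big|,$$
the supremum being taken over analytic polynomials $g,h$ of $L^2$-norm $1$. This is the norm of the small Hankel matrix $(a_{j+l})_{j,l\in\N^2}$ on $\ell^2(\N^2)$. A bounded symbol of this matrix is a function $\phi\in L^\infty(\T^2)$ with $\hat\phi(m)=a_m$ for $m\in\N^2$. Any such function satisfies
$$\|p\|_2^2=\int_{\T^2}p\bar\phi\leq\|\phi\|_\infty\|p\|_1 .$$
For the polynomial of Theorem~\ref{thm:bidisc} this forces $\|\phi\|_\infty>1/\varepsilon$.

\subsection{Brief historical overview}
Holmes, Treil and Volberg \cite[Section 10]{HTV} showed that an estimate used in \cite{FL} is false, without deciding the theorem itself. On the positive side, a small Hankel operator in a Schatten class $S^q$, $q<\infty$, does have a bounded symbol. This is due to Bampouras and Perfekt \cite{BP} in two variables and to Li and Wang \cite{LW} in general. On the negative side, Nehari's theorem fails for the disc, by Brevig and Perfekt \cite{BrP}, and for all bounded convex domains that are not polytopes, by Bampouras \cite{Bam}. Together with Theorem~\ref{thm:main}, the last result shows that it fails for every bounded convex domain in $\R^d$, $d\geq2$.

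Our construction combines several existing ideas. To shrink the support of a function by repeatedly overlapping two independent copies of it is the mechanism of Carleson's counterexample \cite{Car}, in the form presented by Tao \cite{Tao}. Functions whose spectrum avoids the positive quadrant are the obstruction found in \cite{HTV}, and indicators of diagonal strips are studied from this point of view by Abakumov, Domelevo, Petermichl and Poltoratski \cite{ADPP}. Analyticity with respect to an ordered group goes back to Helson and Lowdenslager \cite{HL}. The lacunary substitution of Section~\ref{sec:transfer} is a standard device, see Bourgain \cite{Bou}, and the use of point masses to pass between matrices and integral operators is taken from \cite{CP}. What appears to be new is to run Carleson's iteration with diagonal strips, and the inequality \eqref{eq:Q}, which shows that the Hankel norm then stays bounded.

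\section{Hankel forms on ordered tori}\label{sec:tori}

For $\alpha\in\Z^k$, write $\alpha>0$ if $\alpha\neq0$ and the \textit{last} non-zero entry of $\alpha$ is positive. Write $\alpha\geq0$ if $\alpha>0$ or $\alpha=0$. Let $\A_k$ be the space of trigonometric polynomials on $\T^k\times\T^k$ of the form
$$F(z,w)=\sum_{\alpha\geq0,\ \beta\geq0}c_{\alpha\beta}z^\alpha w^\beta,$$
and define on it the quadratic form
$$Q(F)=|c_{00}|^2+3\sum_{\alpha>0}|c_{\alpha0}|^2+3\sum_{\beta>0}|c_{0\beta}|^2+12\sum_{\alpha,\beta>0}|c_{\alpha\beta}|^2 .$$
Thus $\|F\|_2^2\leq Q(F)\leq12\|F\|_2^2$.

\begin{proposition}\label{prop:model}
Let $n\geq0$ and $k=2^{n+1}-1$. There is a function $B_n\in L^\infty(\T^k\times\T^k)$, with spectrum in $\{\alpha>0,\ \beta>0\}$, such that $\|B_n\|_2=1$, the set $\{B_n\neq0\}$ has measure at most $2/(n+2)$, and
\begin{equation}\label{eq:Q}
\Big|\int F^2\,\overline{B_n}\,\Big|\leq Q(F),\quad F\in\A_k.
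\end{equation}
\end{proposition}

\begin{proof}
Let $B_0=zw$. The left side of \eqref{eq:Q} is then $2|c_{00}c_{11}+c_{10}c_{01}|\leq\|F\|_2^2$, and the other claims are clear.

Suppose that $B_n$ has been constructed. Write the points of $\T^{2k+1}$ as $z=(z_1,z_2,z_3)\in\T\times\T^k\times\T^k$, and split $w$, $\alpha$ and $\beta$ in the same way. Let $\chi=\chi(z_1,w_1)$ be the indicator function of the set $\{\operatorname{Re}(z_1\overline{w_1})>0\}$. It has two properties that we need.
\begin{enumerate}
\item[(i)] Its mean in either variable, the other being fixed, is $1/2$.
\item[(ii)] $\int\chi\,z_1^aw_1^b=0$ if $a,b\in\N$ are not both zero.
\end{enumerate}
The second holds because $\chi(\tau z_1,\tau w_1)=\chi(z_1,w_1)$ for $\tau\in\T$. We define
\begin{equation}\label{eq:rec}
B_{n+1}(z,w)=\chi(z_1,w_1)\big(B_n(z_2,w_3)+B_n(z_3,w_2)\big).
\end{equation}

The sign of a frequency is decided by its last non-zero block, so the spectrum of $B_{n+1}$ lies in $\{\alpha>0,\ \beta>0\}$. The three functions on the right of \eqref{eq:rec} are independent, and $B_n$ has mean zero. Hence $\|B_{n+1}\|_2^2=\frac12(1+1)=1$. Likewise, the measure $\sigma_n$ of $\{B_n\neq0\}$ satisfies
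$$\sigma_{n+1}\leq\tfrac12\big(1-(1-\sigma_n)^2\big)=\sigma_n-\tfrac12\sigma_n^2\leq\frac{2(n+1)}{(n+2)^2}\leq\frac2{n+3},$$
since $t-t^2/2$ is increasing on $[0,1]$.

It remains to prove \eqref{eq:Q} for $B_{n+1}$. Let $F\in\A_{2k+1}$. Say that $\alpha$ has \textit{level} $i$ if $\alpha_i$ is its last non-zero block, and level $0$ if $\alpha=0$. Let $F_{ij}$ be the sum of those terms of $F$ for which $\alpha$ has level $i$ and $\beta$ has level $j$. An index $*$ will indicate summation over the levels $0$ and $1$; for example, $F_{*2}=F_{02}+F_{12}$. Then $F$ is the sum of nine pieces $F_{ij}$, $i,j\in\{*,2,3\}$, and $Q(F)$ is the sum of the nine numbers $Q(F_{ij})$. For fixed $(z_1,w_1)$ these pieces are orthogonal in the remaining variables. They are therefore orthogonal also with respect to
$$\|F\|_\chi^2:=\int\chi|F|^2\leq\|F\|_2^2 .$$

Consider the term $\chi B_n(z_2,w_3)$ of \eqref{eq:rec}, which does not depend on $z_3$. Every frequency of $F$ has $\alpha_3\geq0$, and two such blocks have sum zero only if both vanish. Thus $\int F^2\,dz_3=G^2$, where $G$ is the part of $F$ with $\alpha_3=0$. Every frequency of $G$ has $\alpha_2\geq0$ and $\beta_3\geq0$. So for fixed $(z_1,w_1,w_2)$, the function $G$ belongs to $\A_k$ in the variables $(z_2,w_3)$. Its four parts, which $Q$ weights by $1$, $3$, $3$ and $12$, are respectively
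$$F_{**}+F_{*2},\qquad F_{2*}+F_{22},\qquad F_{*3},\qquad F_{23}.$$
Apply \eqref{eq:Q} to $G$, multiply by $\chi$, and integrate over $(z_1,w_1,w_2)$. This gives
$$\Big|\int F^2\chi\,\overline{B_n(z_2,w_3)}\,\Big|\leq\|F_{**}\|_\chi^2+\|F_{*2}\|_\chi^2+3\|F_{2*}\|_\chi^2+3\|F_{22}\|_\chi^2+3\|F_{*3}\|_\chi^2+12\|F_{23}\|_\chi^2 .$$
The same argument with the roles of $z$ and $w$ exchanged bounds the other term of \eqref{eq:rec} by the same expression with all indices transposed. Adding the two estimates, we obtain
$$\Big|\int F^2\,\overline{B_{n+1}}\,\Big|\leq\sum_{i,j\in\{*,2,3\}}M_{ij}\|F_{ij}\|_\chi^2,\qquad
M=\begin{pmatrix}2&4&3\\4&6&12\\3&12&0\end{pmatrix},$$
with rows and columns listed in the order $*,2,3$.

We finish by checking that $M_{ij}\|F_{ij}\|_\chi^2\leq Q(F_{ij})$ for each entry. If $i,j\in\{2,3\}$, then $Q(F_{ij})=12\|F_{ij}\|_2^2$. For the entries $(*,3)$ and $(3,*)$ we have $Q(F_{ij})\geq3\|F_{ij}\|_2^2$. This leaves three entries.

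The piece $F_{**}$ is an ordinary analytic polynomial in $(z_1,w_1)$, with constant term $F_{00}$. By (i) and (ii),
$$2\|F_{**}\|_\chi^2=|F_{00}|^2+2\|F_{**}-F_{00}\|_\chi^2\leq Q(F_{**}).$$
Next, $F_{02}$ does not depend on $z_1$, so $\|F_{02}\|_\chi^2=\frac12\|F_{02}\|_2^2$ by (i). The inequality $(s+t)^2\leq\frac32s^2+3t^2$ now yields
$$4\|F_{*2}\|_\chi^2\leq6\|F_{02}\|_\chi^2+12\|F_{12}\|_\chi^2\leq3\|F_{02}\|_2^2+12\|F_{12}\|_2^2=Q(F_{*2}).$$
The entry $(2,*)$ is symmetric to this one.
\end{proof}

For $B\in L^1(\T^k\times\T^k)$, let $\|B\|_\Han$ be the supremum of $|\int FG\bar B|$ over $F,G\in\A_k$ of $L^2$-norm $1$. When $k=1$ this agrees with our earlier notation.

\begin{corollary}\label{cor:model}
For every $\varepsilon>0$ there are $k\geq1$ and $B\in\A_k$ such that $\|B\|_2=1$, $\|B\|_1<\varepsilon$ and $\|B\|_\Han<13$.
\end{corollary}

\begin{proof}
By \eqref{eq:Q} and the identity $4FG=(F+G)^2-(F-G)^2$, we have $\|B_n\|_\Han\leq12$. By the Cauchy--Schwarz inequality, $\|B_n\|_1\leq\sqrt{2/(n+2)}$, which is less than $\varepsilon$ for large $n$. The Fej\'er means of $B_n$ belong to $\A_k$ and converge to $B_n$ in $L^2$. They are averages of rotations of $B_n$, and both $\|\cdot\|_1$ and $\|\cdot\|_\Han$ are rotation invariant. Hence a Fej\'er mean of high order, normalized in $L^2$, has the required properties.
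\end{proof}

\section{Transference to the bidisc}\label{sec:transfer}

For a function $\Phi$ on $\T^k\times\T^k$ and an integer $N\geq2$, let
$$\Phi^{[N]}(z,w)=\Phi\big(z,z^N,\ldots,z^{N^{k-1}},\,w,w^N,\ldots,w^{N^{k-1}}\big),\quad (z,w)\in\T^2 .$$

\begin{lemma}\label{lem:transfer}
Let $B\in\A_k$. Then $B^{[N]}$ is an analytic polynomial for all large $N$, and
$$\lim_{N\to\infty}\|B^{[N]}\|_q=\|B\|_q,\quad q=1,2,\qquad\quad\limsup_{N\to\infty}\|B^{[N]}\|_\Han\leq\|B\|_\Han .$$
\end{lemma}

\begin{proof}
For $\nu=(\alpha,\beta)\in\Z^k\times\Z^k$, write $e_\nu=z^\alpha w^\beta$ and
$$L\nu=\Big(\sum_{i=1}^k\alpha_iN^{i-1},\ \sum_{i=1}^k\beta_iN^{i-1}\Big)\in\Z^2,$$
so that $e_\nu^{[N]}$ has frequency $L\nu$. Since $(N-1)(1+N+\cdots+N^{j-1})<N^j$, we have the following rule of signs:
\begin{equation}\label{eq:sign}
\text{if $|\alpha_i|,|\beta_i|<N$ for all $i<k$, the two entries of $L\nu$ have the signs of $\alpha$ and $\beta$.}
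\end{equation}
It follows that $B^{[N]}$ is analytic for large $N$. It also follows that $\int\Phi^{[N]}\to\int\Phi$ when $\Phi$ is a character, and hence, by uniform approximation, when $\Phi$ is continuous. The choice $\Phi=|B|^q$ gives the two limits.

To compare the Hankel norms, we lift functions from $\T^2$ to $\T^k\times\T^k$. Let $\omega(t)=\cos(\pi t/(2N))$ for $|t|<N$ and $\omega(t)=0$ otherwise, and put
$$u(\nu)=\prod_{i=1}^{k-1}\omega(\alpha_i)\,\omega(\beta_i).$$
In each residue class modulo $N$, the function $\omega$ is non-zero at no more than two points, and its squares sum to $1$. To solve $\sum\alpha_iN^{i-1}=m_1$, one chooses $\alpha_1,\ldots,\alpha_{k-1}$ in turn, each freely within a residue class fixed by the previous choices, after which $\alpha_k$ is determined. The same goes for $\beta$. Therefore
\begin{equation}\label{eq:unity}
\sum_{L\nu=m}u(\nu)^2=1,\quad m\in\Z^2,
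\end{equation}
and this sum has at most $4^{k-1}$ non-zero terms. For an analytic polynomial $g$ on $\T^2$, let
$$Jg=\sum_\nu u(\nu)\,\hat g(L\nu)\,e_\nu .$$
This is a finite sum. We have $Jg\in\A_k$ by \eqref{eq:sign}, and $\|Jg\|_2=\|g\|_2$ by \eqref{eq:unity}.

Let $g$ and $h$ be analytic polynomials of norm $1$, and let $\gamma\in\Z^k\times\Z^k$. As $u$ is even,
$$\int Jg\,Jh\,\overline{e_\gamma}=\sum_{m\in\Z^2}\theta_\gamma(m)\,\hat g(m)\,\hat h(L\gamma-m),\qquad\theta_\gamma(m)=\sum_{L\nu=m}u(\nu)u(\nu-\gamma).$$
With $\theta_\gamma$ replaced by $1$, the first sum equals $\int gh\,\overline{e_\gamma^{[N]}}$. Now $0\leq\omega\leq1$ and $\omega$ is $(2/N)$-Lipschitz, so $|u(\nu-\gamma)-u(\nu)|\leq2\|\gamma\|_{\ell^1}/N$. By \eqref{eq:unity}, $|\theta_\gamma(m)-1|\leq4^k\|\gamma\|_{\ell^1}/N$ for every $m$. Applying the Cauchy--Schwarz inequality in $m$ and summing over the finite spectrum of $B$, we find that
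$$\Big|\int Jg\,Jh\,\bar B-\int gh\,\overline{B^{[N]}}\,\Big|\leq\frac{4^k}{N}\sum_\gamma\|\gamma\|_{\ell^1}|\hat B(\gamma)| .$$
The right side is independent of $g$ and $h$ and tends to zero, while the first integral has modulus at most $\|B\|_\Han$.
\end{proof}

\begin{theorem}\label{thm:bidisc}
For every $\varepsilon>0$ there is an analytic polynomial $p$ in two variables such that
$$\|p\|_{L^2(\T^2)}=1,\qquad \|p\|_{L^1(\T^2)}<\varepsilon,\qquad \|p\|_\Han\leq13.$$
\end{theorem}

\begin{proof}
Take $B$ from Corollary~\ref{cor:model}, and let $p=B^{[N]}/\|B^{[N]}\|_2$ with $N$ large.
\end{proof}

In particular, the results of \cite{BP,LW} do not extend from the Schatten classes to the compact operators.

\begin{corollary}
There is a compact small Hankel matrix $(c_{j+l})_{j,l\in\N^2}$ with no bounded symbol.
\end{corollary}

\begin{proof}
Let $p_n$ be given by Theorem~\ref{thm:bidisc} with $\varepsilon=1/n$. On the Banach space of compact small Hankel matrices, consider the continuous functionals $c\mapsto\|p_n\|_1^{-1}\sum_mc_m\overline{\hat p_n(m)}$. Testing on $c=\hat p_n$ shows that their norms are at least $n/13$. By the uniform boundedness principle, they are unbounded at some $c$. If $c$ had a bounded symbol $\phi$, they would be bounded there by $\|\phi\|_\infty$.
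\end{proof}

\section{General domain Hankel operators}\label{sec:hankel}

We first dispose of the interval. The splitting into three pieces and the constant $3$ are familiar from work on truncated Toeplitz operators and Toeplitz matrices; see \cite{BT,BCFMT,NF}. The only tool is the Riesz factorization of $H^1$, in the following form: each $\varphi\in C_c^\infty(\R_+)$ can be written $\varphi=g*h$, where $g,h\in L^2(\R_+)$ and $\|g\|_2\|h\|_2=\|\hat\varphi\|_1$.

\begin{proposition}\label{prop:interval}
If $\Xi=(0,1)$ and $\|\Gamma_f\|\leq1$, then \eqref{eq:dual} holds with $C=3$.
\end{proposition}

\begin{proof}
Assume first that $f$ is continuous on $[0,2]$. Multiplying $g*h$ by $e^{2\pi ix\xi}$ amounts to multiplying both $g$ and $h$ by this function. By Fourier inversion,
\begin{equation}\label{eq:mult}
\Big|\int_0^2f\,\mu\,(g*h)\Big|\leq\|\hat\mu\|_1\|g\|_2\|h\|_2,\quad g,h\in L^2(0,1),
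\end{equation}
whenever $\mu,\hat\mu\in L^1(\R)$. Let $\Lambda(x)=\max(1-|x|,0)$. Then $\|\hat\Lambda\|_1=1$, and
$$\Lambda(x)+\Lambda(x-1)+\Lambda(x-2)=1,\quad 0\leq x\leq2 .$$
We split $\int f\varphi$ accordingly into three terms, and bound each by $\|\hat\varphi\|_1$. For the middle term, use \eqref{eq:mult} with $\mu=\varphi$ and $g=h=1_{(0,1)}$. For the first term, take the Riesz factorization $\varphi=g*h$. Restricting $g$ and $h$ to $(0,1)$ does not alter $g*h$ on $[0,1]$, and $\Lambda$ vanishes on $[1,2]$. So \eqref{eq:mult} applies with $\mu=\Lambda$. The last term follows by the reflection $x\mapsto2-x$.

For general $f$, fix $\varphi$ and choose $I=(\eta,1-\eta)$, $\eta>0$, with $\supp\varphi\subset2I$. Let $\rho\geq0$ be an even mollifier supported in $(-\eta,\eta)$. Then $f*\rho$ is smooth near $\overline{2I}$. Moreover $\|\Gamma_{f*\rho,I}\|\leq1$, because $(f*\rho,g*h)=(f,(g*\rho)*h)$. The first part, rescaled to $I$, gives $|(f*\rho,\varphi)|\leq3\|\hat\varphi\|_1$. Now let the support of $\rho$ shrink to $\{0\}$.
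\end{proof}

In higher dimensions, a single corner of codimension two is enough to carry the counterexample.

\begin{proposition}\label{prop:corner}
Let $d\geq2$, and let $\Xi$ be an open convex set with
\begin{equation}\label{eq:corner}
(0,1)^2\times(-1,1)^{d-2}\subset\Xi\subset\R_+^2\times\R^{d-2}.
\end{equation}
Then there is $f\in\ddd'(\Omega)$ such that $\|\Gamma_f\|\leq13$ and $\Gamma_f$ has no bounded symbol.
\end{proposition}

\begin{proof}
Fix $\psi\in C_c^\infty((-1/2,1/2)^d)$ with $\psi(0)=1$. Let $p=\sum a_mz^{m_1}w^{m_2}$ be as in Theorem~\ref{thm:bidisc}, and let $r>0$. Put $\mathbf1=(1,1)$ and $x_m=(r(m+\mathbf1),0)\in\R^2\times\R^{d-2}$, and define
$$f_{p,r}=\sum_{m\in\N^2}\overline{a_m}\,\delta_{x_m},\qquad\varphi_{p,r}(x)=\sum_{m\in\N^2}a_m\,\psi\Big(\frac{x-x_m}r\Big).$$
We record three facts about this pair. First, $(f_{p,r},\varphi_{p,r})=\sum|a_m|^2=1$. Second,
$$\|\hat\varphi_{p,r}\|_1=\int_{\R^d}|\hat\psi(\xi)|\,\big|p(e^{-2\pi i\xi_1},e^{-2\pi i\xi_2})\big|\,d\xi\leq K\|p\|_1,\qquad K=\sup_\xi\sum_{j\in\Z^d}|\hat\psi(\xi+j)|<\infty .$$
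Third, let $g,h\in C_c^\infty(\R_+^2\times\R^{d-2})$. In the integral $\int g(y)h(x_m-y)\,dy$, write $y=(r(j+t),s)$ with $j\in\N^2$, $t\in(0,1)^2$ and $s\in\R^{d-2}$. The integrand vanishes unless $l=m-j\in\N^2$, and so
$$(f_{p,r},g*h)=r^2\int_{\R^{d-2}}\int_{(0,1)^2}\sum_{j,l\in\N^2}\overline{a_{j+l}}\;g\big(r(j+t),s\big)\,h\big(r(l+\mathbf1-t),-s\big)\,dt\,ds .$$
The matrix $(\overline{a_{j+l}})$ has norm at most $13$. The Cauchy--Schwarz inequality in $(t,s)$ therefore gives $|(f_{p,r},g*h)|\leq13\|g\|_2\|h\|_2$.

Now choose such polynomials $p_n$, $n\geq1$, with $\|p_n\|_1<4^{-n}$. Let $r_0=1$, and choose $r_n>0$ successively so that $r_n(\deg p_n+2)<r_{n-1}/2$. Then $f_n=f_{p_n,r_n}$ and $\varphi_n=\varphi_{p_n,r_n}$ are compactly supported in the box
$$(r_n/2,\,r_{n-1}/2)^2\times(-1,1)^{d-2}\subset\Omega .$$
These boxes are disjoint, and a compact subset of $\Omega$ meets only finitely many of them. Hence $f=\sum_{n\geq1}2^{-n}f_n$ is a distribution on $\Omega$, and $\|\Gamma_f\|\leq13$ by the third fact. On the other hand,
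$$(f,\varphi_n)=2^{-n},\qquad\|\hat\varphi_n\|_1\leq K4^{-n},$$
so \eqref{eq:dual} fails for every $C$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Xi\subset\R^d$ be an open convex polytope, simple or not.
\begin{enumerate}
\item[(a)] If $d=1$, every bounded $\Gamma_f$ has a bounded symbol with $\frac13\|b\|_\infty\leq\|\Gamma_f\|\leq\|b\|_\infty$.
\item[(b)] If $d\geq2$, there is $f\in\ddd'(2\Xi)$ such that $\Gamma_f$ is bounded but has no bounded symbol. This is also the case for $\Xi=\R_+^d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Proposition~\ref{prop:interval} and affine invariance. For (b), choose a point in the relative interior of a $(d-2)$-dimensional face of $\overline\Xi$. It lies on exactly two facets. Take affine coordinates centred at this point in which the two corresponding half-spaces are $\{x_1>0\}$ and $\{x_2>0\}$. Then $\Xi$ is contained in $\R_+^2\times\R^{d-2}$ and agrees with this set near the origin, so \eqref{eq:corner} holds after a dilation. For $\R_+^d$ it holds after a translation. Proposition~\ref{prop:corner} completes the proof.
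\end{proof}

The weak factorization of Paley--Wiener spaces deduced in \cite{CP} also fails for $d\geq2$. Indeed, if $\varphi_n=\sum_jg_j*h_j$ with $g_j,h_j\in L^2(\Xi)$, then pairing with $f_n$ shows that $\sum_j\|g_j\|_2\|h_j\|_2\geq1/13$, whereas $\|\hat\varphi_n\|_1\to0$.

\section{Extension of multi-level block Toeplitz matrices}\label{sec:toep}

A finite $d$-multilevel block Toeplitz matrix has the form $T=(t_{j-l})$, where $j,l\in\{0,\ldots,N-1\}^d$. An infinite extension of $T$ is a matrix $\tilde T=(\tilde t_{j-l})_{j,l\in\N^d}$, where $\tilde t$ is a sequence on $\Z^d$ that agrees with $t$ on $\{-N+1,\ldots,N-1\}^d$. For $d=1$ one can always achieve $\|\tilde T\|\leq3\|T\|$; see \cite{BT,NF}.

\begin{theorem}\label{thm:toep}
Let $d\geq2$ and $C>0$. There is a finite $d$-multilevel block Toeplitz matrix $T$ such that every infinite $d$-multilevel block Toeplitz matrix extending $T$ has norm greater than $C\|T\|$.
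\end{theorem}

\begin{proof}
Suppose first that $d=2$. Let $p=\sum a_mz^{m_1}w^{m_2}$ be given by Theorem~\ref{thm:bidisc} with $\varepsilon=1/(13C)$, and let $N>\deg p$. Put $v=(N-1,N-1)$ and $t_n=\overline{a_{n+v}}$. Reindexing the columns of $T$ by $l\mapsto v-l$ turns it into a section of $(\overline{a_{j+l}})$. Thus $\|T\|\leq13$.

Let $\tilde T$ be a bounded extension. By translation invariance, convolution with $\tilde t$ is bounded on $\ell^2(\Z^2)$ with the same norm. Hence $\tilde t=\hat\phi$ for a function $\phi$ with $\|\phi\|_\infty=\|\tilde T\|$, and
$$1=\sum_ma_m\hat\phi(m-v)\leq\|\phi\|_\infty\|p\|_1 .$$
It follows that $\|\tilde T\|>13C\geq C\|T\|$.

For $d>2$, take the tensor product of $T$ with the identity matrix in the remaining variables. Any extension of this matrix, compressed to $\ell^2(\N^2\times\{0\})$, is an extension of $T$.
\end{proof}

\end{document}
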